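\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=23mm]{geometry}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Co}[Th]{Corollary}
\newtheorem{Lm}[Th]{Lemma}
\newtheorem{Dfi}[Th]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bP}{\vec{\Phi}}
\newcommand{\bPs}{\vec{\Psi}}
\newcommand{\bII}{\vec{\mathrm{I\!I}}}
\newcommand{\bW}{\vec{\mathcal W}}
\newcommand{\dvol}{\,d\textup{vol}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\eps}{\varepsilon}

\title{Energy Quantization for Scale-Invariant Curvature Energies\\ in Even Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study sequences of closed immersed submanifolds of $\R^m$, of even dimension $n$, that are critical for a scale-invariant curvature energy or whose Euler--Lagrange operator is bounded in $L^2$. Assuming an $L^n$ bound on the second fundamental form, we prove that a subsequence converges to a bubble tree, that no energy is lost in the necks, and that the tangent planes do not turn there. For $n\ge4$ this applies to the Graham--Reichert energies. For $n=2$ it gives the energy identity for closed Willmore surfaces with no hypothesis on the conformal class, the residues or the Morse index. The proof rests on the Noether charge of dilations. This charge is positive on every turning neck, while its total through a sphere of $\R^m$ vanishes.
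\end{abstract}

\section{Introduction}

Scale-invariant variational problems lack compactness. A sequence of critical points with bounded energy may concentrate, and rescaling at the concentration points produces further critical points, the bubbles. The energy is said to be quantized if the weak limit and the bubbles account for all of it. Nothing is then lost in the necks, the long annuli that separate consecutive scales. For harmonic maps from a fixed surface this holds even when the equation is satisfied only up to an error bounded in $L^2$, and the necks collapse to points \cite{DT,QT,LW}. In this article we prove the corresponding statement for curvature energies of closed submanifolds of even dimension.\\

The model case is the Willmore energy $W(\bP)=\int_\Sigma|\vec H|^2\dvol$ of a surface. Rivi\`ere \cite{Riv08} wrote its Euler--Lagrange equation as a system of conservation laws, which Bernard \cite{Ber} traced back to Noether's theorem. Bernard--Rivi\`ere \cite{BR} proved quantization when the conformal classes stay in a compact subset of the moduli space. For degenerating conformal classes, Laurain--Rivi\`ere \cite{LR} found that a residue of the conservation laws governs the possible loss of energy, and they obtained quantization when this residue is small enough. Li--Yin--Zhou \cite{LYZ} expressed the loss and the turning of the Gauss map in terms of the residue, and gave explicit non-closed Willmore surfaces illustrating the phenomenon. Martino \cite{Mar} proved quantization in codimension one under a bound on the Morse index. To our knowledge, it has remained open whether a sequence of closed Willmore surfaces can lose energy.\\

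In higher even dimensions the role of $W$ is played by energies such as those of Graham--Reichert \cite{GR}. The regularity of their weak critical points was proved by Bernard--Lan--Martino--Rivi\`ere \cite{BLMR} in dimension four, and by Lan \cite{Lan} in all even dimensions. Martino--Rivi\`ere \cite{MR} proved a weak closure theorem, away from finitely many points, for immersions with bounded energy. Among their open questions they list the behaviour in the regions between these points and the macroscopic limit. We know of no quantization theorem for the critical points of these energies in dimension $n\ge4$.\\

We now fix the setting. Let $n=2h\ge2$ and $m>n$. For an immersion $\bP\colon\Sigma^n\to\R^m$ with induced metric $g$ and second fundamental form $\bII$, set
\begin{equation}\label{E}
E(\bP):=\int_\Sigma\Big(|\nabla^{h-1}\bII|^2+P\Big)\dvol .
\end{equation}
Here $P$ is any fixed linear combination of complete contractions of the tensors
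\[
\big(\nabla^{k_1}\bII\cdot\nabla^{k_2}\bII\big)\otimes\cdots\otimes\big(\nabla^{k_{2s-1}}\bII\cdot\nabla^{k_{2s}}\bII\big),\qquad s\ge2,\quad 0\le k_i\le h-1,\quad \sum_i(k_i+1)=n .
\]
This is the class of \cite{Lan}. Up to a constant factor and integration by parts, it contains the energies of \cite{BLMR} and \cite{GR}. We assume neither positivity nor conformal invariance. If $n=2$, then $P=0$ and $E=4W-4\pi\chi(\Sigma)$.

The Euler--Lagrange operator $\bW=\bW(\bP)$ is the normal field defined by
\[
\frac d{dt}E(\bP+t\vec w)\Big|_{t=0}=\int_\Sigma\bW\cdot\vec w\dvol .
\]
An immersion is \emph{critical} if $\bW=0$. We work with smooth immersions, which for critical points is no restriction by \cite{Riv08,BLMR,Lan}.

A \emph{curvature density} is a continuous function $f$ of the tangent plane and of $\bII,\dots,\nabla^{h-1}\bII$ that is multiplied by $\lambda^{-n}$ when $\bP$ is replaced by $\lambda\bP$. Examples are the integrand of $E$, the function $|\vec H|^n$, and $|\nabla^k\bII|^{n/(k+1)}$ for $k\le h-1$. Convergence of immersions over an open subset of $\R^m$ is recalled in Section~\ref{sec:conv}.

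\begin{Dfi}
A sequence $\bP_j\colon\Sigma_j\to\R^m$ \emph{converges to a bubble tree} if there is a finite rooted tree $\mathcal T$ with the following data. Each vertex $\alpha$ carries points $x_j^\alpha\in\R^m$, scales $\lambda^\alpha_j>0$, a finite set $Z_\alpha\subset\R^m$ and a proper immersion $\bP^\alpha\colon M_\alpha\to\R^m\setminus Z_\alpha$, such that:
\begin{enumerate}[(a)]
\item $x_j^o=0$ and $\lambda_j^o=1$ for the root $o$;
\item $\bP_j^\alpha:=(\bP_j-x_j^\alpha)/\lambda_j^\alpha$ converges to $\bP^\alpha$ over $\R^m\setminus Z_\alpha$;
\item for each child $\beta$ of $\alpha$ we have $\lambda_j^\beta/\lambda_j^\alpha\to0$ and $(x_j^\beta-x_j^\alpha)/\lambda_j^\alpha\to z_\beta$, and $\beta\mapsto z_\beta$ is a bijection from the children of $\alpha$ onto $Z_\alpha$.
\end{enumerate}
For small $\kappa>0$, the \emph{neck} between $\alpha$ and its child $\beta$ is
\[
N_j^\beta(\kappa):=\big\{p\in\Sigma_j:\ \kappa^{-1}\lambda_j^\beta\le|\bP_j(p)-x_j^\beta|\le\kappa\lambda_j^\alpha\big\}.
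\]
\end{Dfi}

Given $\Lambda>0$, we put $\delta_0:=1$ if $n\ge4$ and $\delta_0:=\min\{1,(C_0\Lambda)^{-1}\}$ if $n=2$, where $C_0$ is the constant of Lemma~\ref{vol}. Our main theorem is the following.

\begin{Th}\label{main}
Let $\bP_j\colon\Sigma_j\to\R^m$ be immersions of closed $n$-manifolds, with images in the unit ball, such that
\[
\int_{\Sigma_j}|\bII_j|^n\dvol\le\Lambda,\qquad \sup_j\|\bW(\bP_j)\|_{L^2}<\infty .
\]
Then a subsequence converges to a bubble tree with the following properties, for every $\delta\in(0,\delta_0)$.
\begin{enumerate}[(i)]
\item Every $\bP^\alpha$ with $\alpha\ne o$ is smooth and critical. So is $\bP^o$ if $\|\bW(\bP_j)\|_{L^2}\to0$.
\item For every curvature density $f$,
\[
\lim_{j\to\infty}\int_{\Sigma_j}f\dvol=\sum_{\alpha\in\mathcal T}\int_{M_\alpha}f\dvol ,
\]
and the integrals on the right converge absolutely. In particular $E(\bP_j)\to\sum_\alpha E(\bP^\alpha)$.
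\item For small $\kappa$ and large $j$, the tangent plane of $\bP_j$ oscillates by at most $C\kappa^\delta$ on each component of $N_j^\beta(\kappa)$, with $C$ independent of $\kappa$ and $j$.
\item The second fundamental form of $\bP^\alpha$ is $O(|\bP^\alpha-z|^{\delta-1})$ near each $z\in Z_\alpha$, and $O(|\bP^\alpha|^{-1-\delta})$ at infinity.
\end{enumerate}
\end{Th}

Critical immersions can always be rescaled into the unit ball. In dimension two we thus obtain the following answer to the question above.

\begin{Co}\label{willmore}
Let $\bP_j$ be Willmore immersions of a closed surface into $\R^m$ with $\sup_jW(\bP_j)<\infty$. After translations and dilations, a subsequence converges to a bubble tree of Willmore immersions, and $W(\bP_j)\to\sum_\alpha W(\bP^\alpha)$.
\end{Co}

In higher dimensions, a topological hypothesis removes the singular points of the limit and of the bubbles.

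\begin{Co}\label{remov}
In Theorem~\ref{main}, assume also that $n\ge4$, that $\|\bW(\bP_j)\|_{L^2}\to0$ and that $H^1(\Sigma_j;\mathbb Z_2)=0$. Then, after finitely many points are added to $M_\alpha$, each $\bP^\alpha$ extends to a smooth proper critical immersion into $\R^m$.
\end{Co}

Since Theorem~\ref{main} allows an error in $L^2$, it also applies to gradient flows at infinite time. We do not treat their finite-time singularities.

\begin{Co}\label{flow}
Let $\Sigma$ be closed and connected, and let $(\bP_t)_{t\ge0}$ be a smooth solution of $\partial_t\bP=-\bW(\bP)$ on $\Sigma$. Assume that $\int|\bII_t|^n\dvol$ is bounded and that $E(\bP_t)$ is bounded below; both conditions are automatic if $n=2$. Then there are times $t_j\to\infty$ such that, after translations and dilations, $\bP_{t_j}$ converges to a bubble tree of critical immersions, and $\lim_{t\to\infty}E(\bP_t)=\sum_\alpha E(\bP^\alpha)$.
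\end{Co}

All these results come from a pointwise estimate on annuli of the ambient space. Its constants do not depend on the length of the annulus.

\begin{Th}\label{neck}
Let $\Lambda>0$ and $\delta\in(0,\delta_0)$. There exist $\eps_1,C>0$, depending only on $E$, $m$, $\Lambda$ and $\delta$, with the following property. Let $\bP$ be an immersion of a closed $n$-manifold with $\int|\bII|^n\dvol\le\Lambda$, and let $0<r<R$ satisfy
\[
\int_{\{r<|\bP|<R\}}|\bII|^n\dvol\le\eps_1,\qquad R^{h+1}\|\bW\|_{L^2}\le\eps_1 .
\]
Then
\begin{equation}\label{neckest}
\sum_{k=0}^{h-1}|\bP|^{k+1}|\nabla^k\bII|\le C\bigg(\Big(\frac{|\bP|}R\Big)^\delta+\Big(\frac r{|\bP|}\Big)^\delta\bigg)\qquad\text{on }\{4r\le|\bP|\le R/4\}.
\end{equation}
\end{Th}

The proof starts from the idea behind \cite{BLMR}, which goes back to \cite{Riv08,Ber}. What the Euler--Lagrange equation fails to control at the critical scale can be recovered from the Noether currents of the ambient symmetries, and these are available without conformal coordinates. In \cite{BLMR} the currents are integrated to potentials on a ball. On a neck they have fluxes, which we call charges.

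A neck is close to a plane, and the linearized equation is $\Delta^{h+1}v=0$ on the punctured plane. Its modes grow or decay at a definite rate relative to the scale, with two exceptions: the rotations $Bx$ and the functions $Ax\log|x|$. The second describes a plane that turns slowly as the scale varies. It carries the same energy on every dyadic annulus and is the source of the possible loss.

The charge of rotations is linear in $A$ and can cancel between two necks. We use the charge of dilations instead, which turns out to be a positive definite quadratic form in $A$. Conservation does not force it to vanish on a single neck, because a neck need not separate $\Sigma$. However, all the necks that cross a given sphere of $\R^m$ together bound the part of $\Sigma$ inside that sphere. The sum of their charges is therefore zero, and each $A$ must vanish. For this reason we build the bubble tree in the target rather than in the domain.

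The vanishing of the total charge is an analogue of the Pohozaev identity used for harmonic maps in \cite{LW}. Li--Yin \cite{LY} reduced the analysis of Willmore necks to the linearized equation; we do so by the blow-up argument in weighted norms that is familiar from gluing constructions \cite{PR}. Decompositions in the target are standard for minimal hypersurfaces \cite{BS} and are also used in \cite{MR}. The new point is to combine the positivity of the charge with the summation over all necks.

\subsubsection*{Organization of the paper.}
Section~\ref{sec:prelim} contains the notation, a volume bound and the local estimates. Section~\ref{sec:ann} describes almost flat annuli and the linearized equation. Section~\ref{sec:noether} establishes the conservation and the positivity of the charge of dilations. The theorems and their corollaries are proved in Section~\ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}

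\subsection{Notation}
\begin{enumerate}[(i)]
\item We write $B_\rho(z)$ for balls in $\R^m$, $B^n_\rho$ for balls in $\R^n$ centered at $0$, and $\mathcal B_\rho(p)$ for intrinsic balls in $(\Sigma,g)$. Sets such as $\{r<|\bP|<R\}$ are subsets of $\Sigma$.
\item The tangential and normal parts of the position vector are $\bP^\top$ and $\bP^\perp$. The connection $\nabla$ acts componentwise on $\R^m$-valued tensors, and $D$ is the flat derivative.
\item Norms of $\bW$ are taken over the whole immersion. Since $E$ is scale-invariant,
\begin{equation}\label{scaling}
\|\bW(\bP/\lambda)\|_{L^2}=\lambda^{h+1}\|\bW(\bP)\|_{L^2},\qquad \|\bW(\bP/\lambda)\|_{L^1}=\lambda\|\bW(\bP)\|_{L^1}.
\end{equation}
\item $\mathcal C_\ell$ is the connected $\ell$-fold cover of $\R^n\setminus\{0\}$ with its flat metric, so $\ell=1$ unless $n=2$. We write $x$ both for a point of $\mathcal C_\ell$ and for its projection. The graph of $u\colon\mathcal C_\ell\to\R^{m-n}$ is the immersion $x\mapsto(x,u(x))$.
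\item We fix a smooth function $\chi\colon[0,\infty)\to[0,1]$ equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$.
\end{enumerate}

\subsection{A volume estimate}

The next lemma uses no equation. Its proof is a variant of the argument of Chern--Lashof \cite{CL}.

\begin{Lm}\label{vol}
There is $C_0=C_0(n,m)$ such that every immersion of a closed $n$-manifold satisfies
\[
\vol\big(\bP^{-1}(B_\rho(z))\big)\le C_0\,\rho^n\int_\Sigma|\bII|^n\dvol\qquad\text{for all }z\in\R^m,\ \rho>0 .
\]
\end{Lm}

\begin{proof}
We may take $z=0$ and $\rho=1/4$. Let $\psi(X)=\sqrt{1+|X|^2}$ on $\R^m$, so that $D^2\psi=\psi^{-1}(I-D\psi\otimes D\psi)$. For $|y|<1/2$, set $f_y=\psi\circ\bP-y\cdot\bP$.

A point $p$ is critical for $f_y$ exactly when $y=G(p,\xi):=D\psi(\bP(p))+\xi$ for some normal vector $\xi$ at $p$. The Hessian of $f_y$ at $p$ is then $D^2\psi|_{T_p}-\xi\cdot\bII$, and the absolute value of its determinant is the Jacobian of $G$. At such a point $|\xi|\le3/2$, and the tangential part of $D\psi$ has length at most $1/2$. Hence the eigenvalues of $D^2\psi|_{T_p}$ lie in $[3/(4\psi),1/\psi]$.

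If the Hessian is not positive definite, it follows that $1/\psi\le2|\bII|$, and the Jacobian is at most $C|\bII|^n$. For almost every $y$ the function $f_y$ is Morse; let $m_k(y)$ be its number of critical points of index $k$. The area formula gives
\[
\int_{|y|<1/2}\ \sum_{k\ge1}m_k(y)\,dy\le C\int_\Sigma|\bII|^n\dvol .
\]
On each component of $\Sigma$ we have $m_0\le m_1+1\le m_1+m_n$. So $\int m_0\,dy$ satisfies the same bound.

On the other hand, if $|\bP(p)|<1/4$, $|\bII(p)|\le1$ and $|\xi|<1/4$, then $|G(p,\xi)|<1/2$ and the Hessian is at least $g/4$. By the area formula again, $\vol\{|\bP|<1/4,\ |\bII|\le1\}\le C\int m_0\,dy$. Finally, $\vol\{|\bII|>1\}\le\int|\bII|^n\dvol$.
\end{proof}

\subsection{Elliptic estimates}

Let $\bP(x)=(x,u(x))$ be a graph. A \emph{monomial of weight $d$} is an expression $a(Du)\,D^{k_1+1}u\cdots D^{k_s+1}u$ with $a$ smooth, $k_i\ge1$ and $\sum k_i=d$. The components of $\nabla^k\bII$ are sums of monomials of weight $k+1$, with linear part $(0,D^{k+2}u)$. Hence the integrand of \eqref{E} equals $L[u]\,dx$, where
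\begin{equation}\label{L}
L[u]=|D^{h+1}u|^2+L_1[u].
\end{equation}
Here $L_1$ is a sum of monomials of weight $n$. It depends only on $(Du,\dots,D^{h+1}u)$ and vanishes to third order at $0$. Consequently
\begin{equation}\label{Lprime}
L'[u]\varphi:=\frac d{dt}L[u+t\varphi]\Big|_{t=0}=2D^{h+1}u\cdot D^{h+1}\varphi+\sum_{k=1}^{h+1}N_k[u]\cdot D^k\varphi ,
\end{equation}
where $N_k$ is a sum of monomials of weight $n+1-k$ and vanishes to second order at $0$. Integrating by parts, we obtain
\begin{equation}\label{EL}
2(-\Delta)^{h+1}u+b(Du)\,D^{n+2}u+Q[u]=\sqrt{\det g}\ \pi\bW .
\end{equation}
In this equation $\pi$ is the projection onto $\R^{m-n}$, $b(0)=0$, and $Q$ is a sum of monomials of weight $n+1$ with at least two factors.

We use the Gagliardo--Nirenberg product inequality on a ball: if $k_1+\dots+k_s\le d$ and $1<p<\infty$, then
\begin{equation}\label{GN}
\|D^{k_1}V\cdots D^{k_s}V\|_{L^p}\le C\|V\|_{L^\infty}^{s-1}\|V\|_{W^{d,p}} .
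\end{equation}

\begin{Lm}\label{interior}
If $u\in C^\infty(\overline{B_1^n})$ and $\|Du\|_{L^\infty}$ is small enough, then
\[
\|Du\|_{C^{h,1/2}(B^n_{1/2})}\le C\|Du\|_{W^{n+1,2}(B^n_{1/2})}\le C\big(\|Du\|_{L^\infty(B^n_1)}+\|\bW\|_{L^2}\big).
\]
\end{Lm}

\begin{proof}
Let $1/2\le s<t\le1$. By \eqref{EL}, and \eqref{GN} with $V=Du$,
\begin{equation}\label{lap}
\|\Delta^{h+1}u\|_{L^2(B^n_t)}\le C\|Du\|_{L^\infty}\|Du\|_{W^{n+1,2}(B^n_t)}+C\|\bW\|_{L^2}.
\end{equation}
The interior estimate for $\Delta^{h+1}$ reads
\[
\|Du\|_{W^{n+1,2}(B^n_s)}\le C\|\Delta^{h+1}u\|_{L^2(B^n_t)}+C(t-s)^{-N}\|Du\|_{L^\infty},
\]
with $C$ and $N$ independent of $s$ and $t$. When $\|Du\|_{L^\infty}$ is small, the usual iteration lemma \cite[Ch.~V, Lem.~3.1]{Gia} absorbs the first term on the right of \eqref{lap}. The first inequality of the lemma is Sobolev's embedding.
\end{proof}

We also note that a solution $u\in W^{n+2,p}$, $p>1$, of \eqref{EL} with small gradient and zero right-hand side is smooth. Indeed $D^2u\in L^\infty\cap W^{n,p}$, so $Q[u]\in W^{1,p}$ by \eqref{GN}. Difference quotients then give $u\in W^{n+3,p}_{\rm loc}$, and one iterates.

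Fix a small $\eta_0\in(0,1/2)$. Suppose that $|\bII|\le\eta/\rho$ on $\mathcal B_\rho(p)$, with $\eta\le\eta_0$. Then a neighborhood of $p$ containing $\mathcal B_{\rho/2}(p)$ is a graph over the ball of radius $\rho/2$ in the tangent plane, with $|Du|\le C\eta$. If moreover $\rho^{h+1}\|\bW\|_{L^2}\le1$, Lemma~\ref{interior} gives
\begin{equation}\label{higher}
\sum_{k=0}^{h-1}\rho^{k+1}|\nabla^k\bII|(p)\le C\big(\eta+\rho^{h+1}\|\bW\|_{L^2}\big).
\end{equation}

\begin{Lm}\label{epsreg}
For every $\eta>0$ there is $\eps(\eta)>0$ with the following property. Let $\Sigma$ be closed and let $M$ be a union of components of $\bP^{-1}(B_R(z))$. If
\[
\int_M|\bII|^n\dvol\le\eps(\eta)\qquad\text{and}\qquad R^{h+1}\|\bW\|_{L^2}\le\eps(\eta),
\]
then $R|\bII|\le\eta$ on $M\cap\bP^{-1}(B_{R/2}(z))$.
\end{Lm}

\begin{proof}
Take $z=0$, $R=1$ and $\eps(\eta)\le1$. Let $p$ maximize $(3/4-|\bP|)|\bII|$ on the compact set $M\cap\{|\bP|\le3/4\}$. If the conclusion fails, the maximum exceeds $\eta/4$. Set $c=\min\{\eta/8,\eta_0/2\}$ and $\rho=c/|\bII(p)|$. Then $\rho\le(3/4-|\bP(p)|)/2$, and therefore $|\bII|\le2c/\rho$ on $\mathcal B_\rho(p)\subset M$.

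After rescaling by $\rho^{-1}$, Lemma~\ref{interior} bounds the $C^{0,1/2}$ norm of $\bII$ near $p$. Hence $|\bII|\ge c/(2\rho)$ on $\mathcal B_{c'\rho}(p)$ for some $c'=c'(\eta)>0$. This bounds $\int_M|\bII|^n\dvol$ from below by a positive constant depending only on $\eta$.
\end{proof}

\begin{Lm}\label{cover}
Assume that $\vol\{|\bP|<4\rho\}\le C_0\Lambda(4\rho)^n$, that the set $\{\rho/2\le|\bP|\le3\rho\}$ is compact, and that $|\bP||\bII|\le\eta\le\eta_0$ on it. Then $\{\rho\le|\bP|\le2\rho\}$ is covered by at most $C(\Lambda)$ intrinsic balls, on each of which the tangent plane oscillates by at most $C\eta$.
\end{Lm}

\begin{proof}
Choose a maximal $\rho/4$-separated subset of $\{\rho\le|\bP|\le2\rho\}$. The balls of radius $\rho/4$ around its points cover this set and lie in graphs with $|Du|\le C\eta$. The balls of radius $\rho/8$ are disjoint, and each has volume at least $c\rho^n$.
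\end{proof}

If a connected set is covered by open sets, the oscillation of a map on it is at most the sum of the oscillations on these sets. Lemma~\ref{cover} therefore bounds the oscillation of the tangent plane on a connected subset of an annulus by $C(\Lambda)$ times the sum of $\sup|\bP||\bII|$ over the dyadic scales involved.

\subsection{Convergence of immersions}\label{sec:conv}

Let $U\subset\R^m$ be open, and let $\bPs_j\colon\Sigma_j\to\R^m$ be immersions of closed manifolds. Suppose that, over each compact subset of $U$, their volumes and second fundamental forms are uniformly bounded. Then, along a subsequence, there is a proper $C^1$ immersion $\bPs\colon M\to U$, with $M$ possibly empty or disconnected, which is their limit in the following sense. For each compact $K\subset U$ and all large $j$, there are embeddings $\varphi_j$ of a fixed neighborhood of $\bPs^{-1}(K)$ into $\Sigma_j$ whose images contain $\bPs_j^{-1}(K)$, and $\bPs_j\circ\varphi_j\to\bPs$ in $C^1$. This is Langer's compactness theorem \cite{Langer}, in the local form found in \cite{KS01,Breu}. The bounds on derivatives of $\bII$ assumed there serve only to improve the convergence.

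If in addition $\|\bW(\bPs_j)\|_{L^2}$ is bounded, Lemma~\ref{interior} shows that the local graph functions converge in $C^{h+1}$ and weakly in $W^{n+2,2}$. We then say that $\bPs_j$ \emph{converges to $\bPs$ over $U$}. In this case, for every curvature density $f$, the push-forwards of $f\dvol$ converge as measures on $U$. If $\|\bW(\bPs_j)\|_{L^2}\to0$, we may pass to the limit in \eqref{Lprime}, and $\bPs$ is smooth and critical.

\section{Almost flat annuli}\label{sec:ann}

\begin{Lm}\label{sheets}
Let $0\le r<R$ and $N=\{r<|\bP|<R\}$. Assume that $|\bP|\colon N\to(r,R)$ is proper and that $|\bP||\bII|\le1/2$ on $N$. Then each component of $N$ is of one of two kinds.
\begin{enumerate}[(i)]
\item A \emph{cap}: it is a component of $\{|\bP|<R\}$, and $\inf|\bP|>r$ on it.
\item A \emph{sheet}: it contains no critical point of $|\bP|$, and the gradient lines of $|\bP|$ identify it with $\Gamma\times(r,R)$, where $\Gamma$ is closed and connected.
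\end{enumerate}
At every point of a sheet,
\begin{equation}\label{perp}
|\bP^\perp|\le r+\int_r^{|\bP|}\sup_{\{|\bP|=\rho\}}\big(\rho|\bII|\big)\,d\rho .
\end{equation}
\end{Lm}

\begin{proof}
The Hessian of $|\bP|^2/2$ is $g+\bP\cdot\bII\ge g/2$ on $N$. So every critical point $p_0\in N$ is a nondegenerate minimum. Its basin of attraction in $\{|\bP|<R\}$, for the descending gradient flow, is open and connected, and $|\bP|\ge|\bP(p_0)|>r$ on it.

The basin is also closed in $\{|\bP|<R\}$. Indeed, the trajectory of a limit point stays in a compact subset of $N$ and hence converges to a minimum. The basin of that minimum is open, so the minimum is $p_0$. Thus a component that contains a critical point is a cap. On any other component, $|\bP|$ is a proper submersion to $(r,R)$, which gives (ii).

Parametrize a gradient line in a sheet by $\rho=|\bP|$. Its velocity is $X=\rho\,\bP^\top/|\bP^\top|^2$. Since $\nabla^\perp_X\bP^\perp=-\bII(X,\bP^\top)$, we have $\big|\frac d{d\rho}|\bP^\perp|\big|\le\rho|\bII|$. Integrating from the level $r$, where $|\bP^\perp|\le r$, gives \eqref{perp}.
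\end{proof}

For a given $\delta>0$, write $\omega(\rho):=\max\{\rho^\delta,\rho^{-\delta}\}$.

\begin{Lm}\label{liouville}
Let $0<\delta<1/\ell$, and let $v\colon\mathcal C_\ell\to\R^{m-n}$ satisfy
\[
\Delta^{h+1}v=0,\qquad |v-x\cdot Dv|\le C|x|\,\omega(|x|).
\]
Then $v=Ax\log|x|+Bx$ for some linear maps $A,B\colon\R^n\to\R^{m-n}$.
\end{Lm}

\begin{proof}
The eigenvalues of the Laplacian on the link $\{|x|=1\}$ are $k(k+n-2)$, with $0\le k\in\ell^{-1}\mathbb Z$. For a corresponding eigenfunction $Y$ and $\rho=|x|$,
\[
\Delta^{h+1}(\rho^\lambda Y)=\rho^{\lambda-n-2}\,Y\prod_{i=0}^h(\lambda-k-2i)(\lambda-2+k+2i).
\]
The coefficient of $Y$ in $v$ is thus a finite sum of terms $\rho^\lambda p_\lambda(\log\rho)$. Here $\lambda$ is a root of the product, and $p_\lambda$ is a polynomial of degree less than the multiplicity of $\lambda$. All roots lie in $\ell^{-1}\mathbb Z$.

The operator $1-\rho\,\partial_\rho$ is injective on the terms with $\lambda\ne1$. The growth condition at $0$ and at $\infty$ therefore excludes all of them. The root $\lambda=1$ occurs only for $k=1$, and it is then double. The eigenfunctions with $k=1$ are the restrictions of linear functions.
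\end{proof}

\section{The Noether charge of dilations}\label{sec:noether}

For a function $u$ on the annulus $\{1\le|x|\le4\}\subset\mathcal C_\ell$, we define its \emph{charge of dilations} by
\begin{equation}\label{charge}
\mathcal D[u]:=\int_{\{1<|x|<4\}}L'[u]\Big(\chi(|x|)\,(u-x\cdot Du)\Big)\,dx-\int_{\{|x|=1\}}L[u].
\end{equation}
Our first identity is the integrated form of the conservation law.

\begin{Lm}\label{conserv}
Let $\Sigma$ be closed and let $\mathcal A_1,\dots,\mathcal A_I\subset\Sigma$ be disjoint. Assume that, after a rotation of $\R^m$ depending on $i$, the restriction $\bP|_{\mathcal A_i}$ is the graph of a function $u_i$ over $\{1\le|x|\le4\}\subset\mathcal C_{\ell_i}$. Let $\zeta\in C^\infty(\Sigma)$ be equal to $\chi(|x|)$ on each $\mathcal A_i$ and locally constant outside $\bigcup_i\mathcal A_i$. Then
\[
\sum_{i=1}^I\mathcal D[u_i]=\int_\Sigma\zeta\,\bW\cdot\bP\dvol .
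\]
\end{Lm}

\begin{proof}
The right-hand side is the derivative of $E(e^{t\zeta}\bP)$ at $t=0$. Outside $\bigcup_i\mathcal A_i$, the variation is locally a dilation, so the integrand of $E$ does not depend on $t$.

On $\mathcal A_i$, the immersion $e^{t\zeta}\bP$ parametrizes the graph over $\{e^t\le|x|\le4\}$ of the function $u^t$ defined by
\[
u^t\big(e^{t\chi(|x|)}x\big)=e^{t\chi(|x|)}u_i(x).
\]
We have $\partial_tu^t|_{t=0}=\chi\,(u_i-x\cdot Du_i)$. Differentiating $\int_{\{e^t<|x|<4\}}L[u^t]\,dx$ at $t=0$ gives $\mathcal D[u_i]$.
\end{proof}

Let $\mathcal D_0$ be the expression \eqref{charge} with $L[u]$ replaced by its quadratic part $|D^{h+1}u|^2$. By \eqref{L} and \eqref{Lprime}, if $a_j\to0$ and $v_j\to v$ in $C^{h+1}\cap W^{h+2,2}$ on the annulus, then
\begin{equation}\label{limitcharge}
a_j^{-2}\,\mathcal D[a_jv_j]\to\mathcal D_0[v].
\end{equation}
Our second identity gives the sign of the charge.

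\begin{Lm}\label{positive}
If $v=Ax\log|x|+Bx$ on $\mathcal C_\ell$, then
\[
\mathcal D_0[v]=\int_{\{|x|=1\}}|D^{h+1}v|^2 .
\]
In particular $\mathcal D_0[v]\ge0$, with equality only if $A=0$.
\end{Lm}

\begin{proof}
Write $t=\log|x|$. Since $D^{h+1}(Ax)=0$, there are tensors $T_1,\dots,T_{h+1}$ on the link such that, for every smooth function $\varphi$,
\[
D^{h+1}\big(\varphi(t)Ax\big)=|x|^{-h}\sum_{i=1}^{h+1}\varphi^{(i)}(t)\,T_i .
\]
The choice $\varphi(t)=t$ shows that $D^{h+1}v=|x|^{-h}T_1$.

Now take $\varphi(t)=\chi(e^t)$. Then $\int\varphi'\,dt=-1$, and $\int\varphi^{(i)}dt=0$ for $i\ge2$. We have $v-x\cdot Dv=-Ax$, and $|x|^{-2h}dx$ is the product of $dt$ with the measure of the link. Hence
\[
\mathcal D_0[v]=-2\sum_{i=1}^{h+1}\int\varphi^{(i)}dt\int_{\{|x|=1\}}T_1\cdot T_i-\int_{\{|x|=1\}}|T_1|^2=\int_{\{|x|=1\}}|T_1|^2 .
\]
If $T_1=0$, then $v$ is locally a polynomial, which forces $A=0$.
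\end{proof}

\section{Proof of Theorem~\ref{main}}\label{sec:proof}

\subsection{Decay in the necks}

\begin{proof}[Proof of Theorem~\ref{neck}]
Set $\gamma(\rho)=(\rho/R)^\delta+(r/\rho)^\delta$. Apply Lemma~\ref{epsreg} to the balls $B_{|z|/2}(z)$ with $2r\le|z|\le R/2$. It shows that $|\bP||\bII|$ is as small as we wish on $\{2r\le|\bP|\le R/2\}$ once $\eps_1$ is small. By \eqref{higher} with $\rho=|\bP(p)|/2$, it is therefore enough to prove
\begin{equation}\label{goal}
|\bP||\bII|\le C\gamma(|\bP|)\qquad\text{on }\{2r\le|\bP|\le R/2\}.
\end{equation}

\smallskip
\noindent\textbf{Step 1. Normalization.}
Suppose that no pair $(\eps_1,C)$ works. Then there are $\bP_j$, $r_j$ and $R_j$ satisfying the hypotheses with $\eps_1=1/j$, such that
\[
\Theta_j:=\max_{\{2r_j\le|\bP_j|\le R_j/2\}}\frac{|\bP_j||\bII_j|}{\gamma_j(|\bP_j|)}\to\infty .
\]
Let $p_j$ be a maximum point, and rescale so that $|\bP_j(p_j)|=1$. Put $a_j:=|\bII_j(p_j)|$. Then $a_j\to0$, and
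\[
R_j^{-\delta}+r_j^\delta=a_j/\Theta_j=o(a_j).
\]
In particular $r_j\to0$ and $R_j\to\infty$. We have $\gamma_j(\rho)\le\gamma_j(1)\,\omega(\rho)$, $\delta<1$ and $h+1\ge2$. It follows that
\begin{gather}
|\bP_j||\bII_j|\le a_j\,\omega(|\bP_j|)\qquad\text{on }\{2r_j\le|\bP_j|\le R_j/2\},\label{b1}\\
r_j=o(a_j),\qquad \|\bW(\bP_j)\|_{L^2}\le R_j^{-h-1}=o(a_j^2).\label{b2}
\end{gather}

For large $j$, Lemma~\ref{sheets} applies to $\{2r_j<|\bP_j|<R_j/2\}$. A cap is a component of $\{|\bP_j|<R_j/2\}$ on which $\int|\bII_j|^n\dvol\le1/j$. By Lemma~\ref{epsreg}, it satisfies $|\bII_j|\le2/R_j=o(a_j)$ wherever $|\bP_j|<R_j/4$. Hence $p_j$ lies on a sheet. On all sheets, \eqref{perp} and \eqref{b1} give
\begin{equation}\label{b3}
|\bP_j^\perp|\le2r_j+Ca_j|\bP_j|\,\omega(|\bP_j|).
\end{equation}

\smallskip
\noindent\textbf{Step 2. The sheets are graphs.}
Every sheet meets $\{|\bP_j|=1\}$, and so contains an intrinsic ball of definite volume inside $\{|\bP_j|<2\}$. By Lemma~\ref{vol} the number of sheets is bounded, and we may assume that it is a constant $I$.

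Consider one sheet $S_j$. Rotate $\R^m$ so that the tangent plane at some point of $S_j\cap\{|\bP_j|=1\}$ is $\R^n\times\{0\}$, and write $\bP_j=(x,u_j)$. Fix $K\ge8$. The set $S_j\cap\{K^{-1}\le|\bP_j|\le K\}$ is connected. By Lemma~\ref{cover} and \eqref{b1}, all its tangent planes are within $C_Ka_j$ of $\R^n\times\{0\}$. Together with \eqref{b2} and \eqref{b3}, this gives $|u_j|\le C_Ka_j$ on this set.

For large $j$, the map $x$ is thus a local diffeomorphism there, and $|x|$ increases along the gradient lines of $|\bP_j|$. Consequently $x$ restricts to a connected finite covering of the annulus $\{2/K<|x|<K/2\}$. Its degree $\ell$ does not depend on $K$. If $n\ge4$, then $\ell=1$. If $n=2$, the part of $S_j$ over $\{1/2<|x|<2\}$ has area at least $15\pi\ell/4$ and is mapped into $B_3(0)$, so $\ell\le C_0\Lambda$ by Lemma~\ref{vol}. In both cases $\delta<1/\ell$. Passing to a subsequence, we may assume that $\ell$ is constant.

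We may now regard $u_j$ as a function on annuli that exhaust $\mathcal C_\ell$, with $|u_j|+|Du_j|=O(a_j)$ on compact sets.

\smallskip
\noindent\textbf{Step 3. The linearized limit.}
By Lemma~\ref{interior} and \eqref{b2}, the functions $v_j=u_j/a_j$ are bounded in $W^{n+2,2}_{\rm loc}(\mathcal C_\ell)$. A subsequence converges to some $v$ in $C^{h+1}_{\rm loc}$ and in $W^{n+1,2}_{\rm loc}$. Note that $n+1\ge h+2$. Dividing \eqref{lap} by $a_j$, we find $\Delta^{h+1}v=0$.

The vector $(x,x\cdot Du_j)$ is tangent to the graph, so $|\bP_j^\perp|=(1+o(1))\,|u_j-x\cdot Du_j|$ on compact sets. By \eqref{b2} and \eqref{b3}, we obtain $|v-x\cdot Dv|\le C|x|\,\omega(|x|)$. Lemma~\ref{liouville} now applies.

Doing this for every sheet, we obtain functions $u_{j,i}$ and limits
\[
v_i=A_ix\log|x|+B_ix,\qquad 1\le i\le I .
\]
Since $|\bII_j(p_j)|=a_j$ and the convergence holds in $C^2_{\rm loc}$, some $v_i$ has nonzero Hessian. Hence
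\begin{equation}\label{nonzero}
A_i\ne0\quad\text{for at least one }i .
\end{equation}

\smallskip
\noindent\textbf{Step 4. The total charge.}
Let $\mathcal A_{j,i}$ be the part of the $i$-th sheet lying over $\{1\le|x|\le4\}$. Define $\zeta_j$ on $\Sigma_j$ as follows:
\begin{itemize}
\item $\zeta_j=\chi(|x|)$ on each $\mathcal A_{j,i}$;
\item $\zeta_j=1$ on $\{|\bP_j|\le2r_j\}$, and on the part of each sheet between this set and $\mathcal A_{j,i}$;
\item $\zeta_j=0$ elsewhere, in particular on the caps.
\end{itemize}
Each cap is a whole component of $\{|\bP_j|<R_j/2\}$, so $\zeta_j$ is smooth. It is supported in $\{|\bP_j|<4\}$. By Lemmas~\ref{conserv} and~\ref{vol}, and by \eqref{b2},
\[
\Big|\sum_{i=1}^I\mathcal D[u_{j,i}]\Big|\le4\,\vol\{|\bP_j|<4\}^{1/2}\,\|\bW(\bP_j)\|_{L^2}=o(a_j^2).
\]
Dividing by $a_j^2$ and using \eqref{limitcharge}, we get $\sum_i\mathcal D_0[v_i]=0$. By Lemma~\ref{positive}, every $A_i$ vanishes. This contradicts \eqref{nonzero} and proves \eqref{goal}.
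\end{proof}

\subsection{The bubble tree}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\eps_0=\eps(1)$ be given by Lemma~\ref{epsreg}, and let $\eps_1$ be given by Theorem~\ref{neck} for the exponent $\delta_0/2$. Set $\eps_2=\min\{\eps_0/3,\eps_1/2\}$. We pass to subsequences without further comment.

\smallskip
\noindent\textbf{Step 1. The limit at a vertex.}
Suppose that $x_j^\alpha$ and $\lambda_j^\alpha$ have been chosen, starting with the root. Let $\mu_j$ be the push-forward of $|\bII|^n\dvol$ by $\bP_j^\alpha$, and let $\mu$ be the weak limit of these measures. By \eqref{scaling}, $\|\bW(\bP_j^\alpha)\|_{L^2}$ is bounded, and it tends to $0$ if $\alpha\ne o$.

If $\mu(\{z\})<\eps_0$, Lemma~\ref{epsreg} bounds the second fundamental forms over a neighborhood of $z$. Lemma~\ref{vol} then gives $\mu(\{z\})=0$. So the set $Z_\alpha$ of atoms of $\mu$ is finite, and each atom has mass at least $\eps_0$. By Section~\ref{sec:conv}, $\bP_j^\alpha$ converges over $\R^m\setminus Z_\alpha$ to some $\bP^\alpha$, and (i) holds.

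\smallskip
\noindent\textbf{Step 2. The children.}
Let $z\in Z_\alpha$ have mass $\mathfrak m$. Choose $R>0$ so small that
\[
\mu\big(\overline{B_{2R}(z)}\big)<\mathfrak m+\eps_2,\qquad R^{h+1}\sup_j\|\bW(\bP^\alpha_j)\|_{L^2}\le\eps_1 .
\]
Let $r_j$ be the least radius for which some $y_j\in\overline{B_R(z)}$ satisfies $\mu_j(\overline{B_{r_j}(y_j)})\ge\mathfrak m-\eps_2$. Then $r_j>0$, because $\mu_j$ has no atoms, and $r_j\to0$. Every limit point of $(y_j)$ is an atom of mass at least $\mathfrak m-\eps_2>\eps_2$, so $y_j\to z$. For large $j$ we therefore have
\begin{equation}\label{smallneck}
\mu_j\big(B_R(y_j)\setminus\overline{B_{r_j}(y_j)}\big)\le2\eps_2\le\eps_1 .
\end{equation}

Attach to $z$ a child $\beta$, with $x_j^\beta=x_j^\alpha+\lambda_j^\alpha y_j$ and $\lambda_j^\beta=\lambda_j^\alpha r_j$. Every atom at the vertex $\beta$ has mass at most $\mathfrak m-\eps_2$. Otherwise a ball of radius $r_j/2$, centered within $O(r_j)$ of $y_j$, would contradict the minimality of $r_j$. The masses thus drop by $\eps_2$ at each generation, and each vertex has at most $\Lambda/\eps_0$ children. Hence the construction ends with a finite tree.

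\smallskip
\noindent\textbf{Step 3. The necks.}
By \eqref{smallneck}, Theorem~\ref{neck} applies to $\bP_j^\alpha-y_j$ with the radii $r_j$ and $R$. Write $\rho=|\bP_j-x_j^\beta|$. For small $\kappa$ and large $j$, we obtain
\begin{equation}\label{onneck}
\sum_{k=0}^{h-1}\rho^{k+1}|\nabla^k\bII_j|\le C\Big(\big(\rho/\lambda_j^\alpha\big)^\delta+\big(\lambda_j^\beta/\rho\big)^\delta\Big)\qquad\text{on }N_j^\beta(\kappa),
\end{equation}
at first with $\delta=\delta_0/2$.

By homogeneity, a curvature density satisfies $|f|\le C\sum_{k\le h-1}|\nabla^k\bII|^{n/(k+1)}$, and all the exponents $n/(k+1)$ are at least $2$. Summing over dyadic values of $\rho$ with the help of Lemma~\ref{vol}, we find
\begin{equation}\label{noenergy}
\int_{N_j^\beta(\kappa)}|f|\dvol\le C\kappa^{2\delta}.
\end{equation}
In particular, $\int_{N_j^\beta(\kappa)}|\bII_j|^n\dvol$ is as small as we wish when $\kappa$ is small. We may therefore apply Theorem~\ref{neck} again with any $\delta<\delta_0$. So \eqref{onneck} and \eqref{noenergy} hold for all such $\delta$, after decreasing $\kappa$.

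Statement (iii) follows from \eqref{onneck} and Lemma~\ref{cover}. Passing to the limit in \eqref{onneck}, at the scale $\lambda_j^\alpha$ and at the scale $\lambda_j^\beta$, gives (iv). It also gives the analogous bounds for $\nabla^k\bII$, and hence the integrability of $f$ on each $M_\alpha$.

\smallskip
\noindent\textbf{Step 4. The energy identity.}
For small $\kappa$ and large $j$, the manifold $\Sigma_j$ is the disjoint union of the necks and of the regions
\[
\Omega_j^\alpha(\kappa)=\big\{|\bP_j^\alpha|<\kappa^{-1}\big\}\setminus\bigcup_{\beta\text{ child of }\alpha}\big\{|\bP_j-x_j^\beta|\le\kappa\lambda_j^\alpha\big\}.
\]
For all but countably many $\kappa$, the integral of $f$ over $\Omega_j^\alpha(\kappa)$ converges to its integral over
\[
\big\{|\bP^\alpha|<\kappa^{-1},\ \operatorname{dist}(\bP^\alpha,Z_\alpha)>\kappa\big\}\subset M_\alpha .
\]
Letting $j\to\infty$ and then $\kappa\to0$, we deduce (ii) from \eqref{noenergy}.
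\end{proof}

Corollary~\ref{willmore} is the case $n=2$ and $f=|\vec H|^2$, since $\int|\bII|^2\dvol=4W-4\pi\chi(\Sigma)$.

\subsection{The Noether charge of translations}

For Willmore surfaces, the link between point singularities and the charge of translations is classical \cite{KS04,Riv08}. We use the same charge here.

\begin{proof}[Proof of Corollary~\ref{remov}]
Fix $\alpha$ and $z\in Z_\alpha$, translate so that $z=0$, and take $\delta=3/4$. By (i) and (iv), Lemma~\ref{sheets} applies to $\bP^\alpha$ with $r=0$ and some small $R$. Every component that meets $\{|\bP^\alpha|\le R/2\}$ also meets the compact set $\{|\bP^\alpha|=R/2\}$, so there are finitely many of them. The caps stay away from $0$. It is thus enough to extend each sheet smoothly by one point.

On a sheet, \eqref{perp} gives $|(\bP^\alpha)^\perp|\le C|\bP^\alpha|^{1+\delta}$. By Lemma~\ref{cover}, the tangent planes converge at the rate $|\bP^\alpha|^\delta$ to a plane, which we take to be $\R^n\times\{0\}$. We argue as in Step~2 of the proof of Theorem~\ref{neck} and use $n\ge4$. Near $0$, the sheet is then the graph of a function $u$ on a punctured ball, with $|u|+|x||Du|\le C|x|^{1+\delta}$. Lemma~\ref{interior} and \eqref{lap}, applied at each scale, yield
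\begin{equation}\label{decay}
|D^ku|\le C|x|^{1+\delta-k}\quad(k\le h+1),\qquad \|\Delta^{h+1}u\|_{L^2(\{\rho<|x|<2\rho\})}\le C\rho^{2\delta-h-1}.
\end{equation}
Hence $u\in W^{h+1,2}$ on the whole ball. Since $2\delta>1$, the function $F$ that equals $\Delta^{h+1}u$ away from $0$ belongs to $L^p$ for some $p>1$.

Set $\chi_\rho(x)=\chi(|x|/\rho)$ and let $e\in\R^{m-n}$. We claim that, for small $\rho$,
\begin{equation}\label{force}
\int L'[u](\chi_\rho e)\,dx=0 .
\end{equation}
The part of the sheet over $\{\rho\le|x|\le4\rho\}$ is the $C^{h+1}$ limit of graphs $u_j$, which are restrictions of $\bP_j^\alpha$ to embedded annuli in $\Sigma_j$. As $H^1(\Sigma_j;\mathbb Z_2)=0$, such an annulus separates its component of $\Sigma_j$. So $\chi_\rho$ extends to a smooth function $\zeta_j\colon\Sigma_j\to[0,1]$ that is locally constant outside the annulus.

Consider the variation $\bP_j^\alpha+t\zeta_j(0,e)$. By the translation invariance of $E$, by \eqref{scaling} and by Lemma~\ref{vol},
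\[
\Big|\int L'[u_j](\chi_\rho e)\,dx\Big|\le|e|\,\|\bW(\bP_j^\alpha)\|_{L^1}=|e|\,\lambda_j^\alpha\|\bW(\bP_j)\|_{L^1}\to0 .
\]
This proves \eqref{force}.

Now let $\varphi$ be a test function on the ball. By \eqref{decay}, we have $|N_k[u]|\le C|x|^{2\delta+k-n-1}$ in \eqref{Lprime}. Using \eqref{force} with $e=\varphi(0)$, we obtain
\begin{align*}
2\int D^{h+1}u\cdot D^{h+1}(\chi_\rho\varphi)\,dx&=\int L'[u]\big(\chi_\rho(\varphi-\varphi(0))\big)\,dx-\sum_{k=1}^{h+1}\int N_k[u]\cdot D^k(\chi_\rho\varphi)\,dx\\
&=O(\rho^\delta)+O(\rho^{2\delta-1}).
\end{align*}
Write $\varphi=\chi_\rho\varphi+(1-\chi_\rho)\varphi$ and let $\rho\to0$. We conclude that $\Delta^{h+1}u=F$ in the sense of distributions on the whole ball. The Calder\'on--Zygmund estimates give $u\in W^{n+2,p}_{\rm loc}$. By the remark after Lemma~\ref{interior}, $u$ is smooth near $0$.
\end{proof}

\subsection{The gradient flow}

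\begin{proof}[Proof of Corollary~\ref{flow}]
Write $\tau(t)=\|\bW(\bP_t)\|_{L^2}$, and let $V(t)$ be the volume of $\bP_t$. We have $\frac d{dt}E(\bP_t)=-\tau^2$, so $\int_0^\infty\tau^2\,dt<\infty$. Hence there are times $t_j\to\infty$ with $\sqrt{t_j}\,\tau(t_j)\to0$.

The first variation of volume and H\"older's inequality give $V'\le CV^{1/2-1/n}\tau$. It follows that $V^{1/2+1/n}\le C(1+\sqrt t)$. By Topping's inequality \cite{Top}, the diameter $d(t)$ of the closed connected immersion $\bP_t$ satisfies
\[
d\le C\int_\Sigma|\vec H|^{n-1}\dvol\le CV^{1/n}.
\]
Since $(h+1)/n=1/2+1/n$, we conclude that $d(t_j)^{h+1}\tau(t_j)\to0$.

Translate $\bP_{t_j}$ so that its image contains $0$, and divide it by $2d(t_j)$. By \eqref{scaling}, the resulting immersions satisfy the hypotheses of Theorem~\ref{main}, with $\|\bW\|_{L^2}\to0$. The corollary follows from (i), (ii) and the monotonicity of $E(\bP_t)$.
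\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Ber} Y. Bernard, \emph{Noether's theorem and the Willmore functional}, Adv. Calc. Var. 9 (2016).
\bibitem{BLMR} Y. Bernard, T. Lan, D. Martino, T. Rivi\`ere, \emph{The regularity of critical points to scale-invariant curvature energies in dimension 4}, arXiv preprint (2025).
\bibitem{BR} Y. Bernard, T. Rivi\`ere, \emph{Energy quantization for Willmore surfaces and applications}, Ann. of Math. 180 (2014).
\bibitem{Breu} P. Breuning, \emph{Immersions with bounded second fundamental form}, J. Geom. Anal. 25 (2015).
\bibitem{BS} R. Buzano, B. Sharp, \emph{Qualitative and quantitative estimates for minimal hypersurfaces with bounded index and area}, Trans. Amer. Math. Soc. 370 (2018).
\bibitem{CL} S.-S. Chern, R. K. Lashof, \emph{On the total curvature of immersed manifolds}, Amer. J. Math. 79 (1957).
\bibitem{DT} W. Ding, G. Tian, \emph{Energy identity for a class of approximate harmonic maps from surfaces}, Comm. Anal. Geom. 3 (1995).
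\bibitem{Gia} M. Giaquinta, \emph{Multiple Integrals in the Calculus of Variations and Nonlinear Elliptic Systems}, Princeton University Press, 1983.
\bibitem{GR} C. R. Graham, N. Reichert, \emph{Higher-dimensional Willmore energies via minimal submanifold asymptotics}, Asian J. Math. 24 (2020).
\bibitem{KS01} E. Kuwert, R. Sch\"atzle, \emph{The Willmore flow with small initial energy}, J. Differential Geom. 57 (2001).
\bibitem{KS04} E. Kuwert, R. Sch\"atzle, \emph{Removability of point singularities of Willmore surfaces}, Ann. of Math. 160 (2004).
\bibitem{Lan} T. Lan, \emph{Regularity of critical immersions for scale-invariant curvature energies in even dimensions}, arXiv:2609.39606.
\bibitem{Langer} J. Langer, \emph{A compactness theorem for surfaces with $L_p$-bounded second fundamental form}, Math. Ann. 270 (1985).
\bibitem{LR} P. Laurain, T. Rivi\`ere, \emph{Energy quantization of Willmore surfaces at the boundary of the moduli space}, Duke Math. J. 167 (2018).
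\bibitem{LY} Y. Li, H. Yin, \emph{3-circle theorem for Willmore surfaces I}, arXiv preprint (2024).
\bibitem{LYZ} Y. Li, H. Yin, J. Zhou, \emph{3-circle theorem for Willmore surfaces II: degeneration of the complex structure}, arXiv preprint (2024).
\bibitem{LW} F.-H. Lin, C. Wang, \emph{Energy identity of harmonic map flows from surfaces at finite singular time}, Calc. Var. Partial Differential Equations 6 (1998).
\bibitem{Mar} D. Martino, \emph{Energy quantization for Willmore surfaces with bounded index}, arXiv preprint (2023).
\bibitem{MR} D. Martino, T. Rivi\`ere, \emph{Weak immersions with second fundamental form in a critical Sobolev space}, arXiv:2510.10594.
\bibitem{PR} F. Pacard, T. Rivi\`ere, \emph{Linear and Nonlinear Aspects of Vortices}, Birkh\"auser, 2000.
\bibitem{QT} J. Qing, G. Tian, \emph{Bubbling of the heat flows for harmonic maps from surfaces}, Comm. Pure Appl. Math. 50 (1997).
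\bibitem{Riv08} T. Rivi\`ere, \emph{Analysis aspects of Willmore surfaces}, Invent. Math. 174 (2008).
\bibitem{Top} P. Topping, \emph{Relating diameter and mean curvature for submanifolds of Euclidean space}, Comment. Math. Helv. 83 (2008).
\end{thebibliography}

\end{document}
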